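# Shape Composition and Packing in Almost Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the selection of shapes from a planar dictionary so that they explain an image or pack a container. For $n$ weighted shapes of bounded complexity, with arbitrary sizes and orientations, we find a $(1-\varepsilon)$-optimal packing deterministically in time $n^{(\varepsilon^{-1}\log\log n)^{O(1)}}$. The best previous bound, even for unweighted line segments, was $n^{(\varepsilon^{-1}\log n)^{O(1)}}$. As a consequence, for any image and any such dictionary, we compute a union-and-difference composition of at most $s$ shapes that nearly matches every composition of $s$ shapes with bounded overlap. No contrast or incoherence condition is needed. The algorithm solves a linear program indexed by regions with short descriptions. Its analysis rests on a separator theorem in which the pieces of a cut have unequal prices.

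## 1 Introduction

A printed word, a group of partly hidden objects and a solved jigsaw puzzle are all assembled from known parts. Recovering the assembly means choosing a few entries from a large dictionary that lists every prototype in every pose.

Aghasi and Romberg [3] formalized this choice as the cardinal shape composition problem and proposed an $\ell_1$-constrained convex proxy. They showed that the proxy is exact for disjoint dictionary elements, and that it recovers a clearly visible target when the other elements have small geometric coherence with it. Their sequel [4] weakens the visibility assumption. These results leave open how well the combinatorial problem can be solved for an arbitrary image and a dictionary crowded with near-duplicates.

The difficulty is already present when the chosen shapes must be disjoint, as in the packing application of [3]. This is the geometric maximum weight independent set problem. It has polynomial-time approximation schemes for fat objects [7] and unweighted pseudo-disks [8]. Constant factors are known for unweighted axis-parallel rectangles [19] and convex polygons with few edge directions [14]. For segments or convex polygons in general, the best published polynomial-time ratios are $n^{\varepsilon}$ and $\mathrm{OPT}^{\varepsilon}$ [13, 10].

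Building on [2], Adamaszek, Har-Peled and Wiese [1] obtained a $(1-\varepsilon)$-approximation for polygons in time $n^{(\varepsilon^{-1}\log n)^{O(1)}}$. Bonnet and Chang [6] recently extended this running time to much larger graph classes. Chuzhoy and Ene [9] replaced $\log n$ by $\log\log n$ for unweighted axis-parallel rectangles. We obtain this exponential reduction of the exponent for all weighted shapes of bounded complexity.

The schemes of [1, 2] cut an optimal solution recursively along curves with at least logarithmically many pieces, and spend about $\log n$ bits to name each piece. We reduce the average cost of a piece to $(\log\log n)^{O(1)}$ bits. A piece need not follow a shape of the optimum, since any dictionary arc running close to that shape will do. If such arcs are common among those that fit in the current region, one of them is cheap to name. If they are rare, then far fewer arcs will fit in the smaller regions that follow. Over the whole recursion, this can cost a given shape only about $\log n$ bits.

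### 1.1 Shape Composition and Geometric Packing

A *shape* is a compact polygonal set with connected interior, possibly with holes. Two shapes *overlap* if their interiors meet. A *packing* is a set of pairwise non-overlapping shapes.

We assume general position: the boundary of a shape consists of disjoint simple curves, vertices have distinct abscissas, and non-overlapping shapes are disjoint. A slight shrinking and perturbation achieves this.

Cutting the boundary of a shape at its local extrema in $x$, called *tips*, gives $x$-monotone *arcs*. A $t$-gon has at most $t$ arcs, and every convex polygon has two. Segments are handled by thickening them slightly.

**Theorem 1.1.** *Given a dictionary $\mathfrak D$ of $n$ shapes with positive weights and at most $t$ arcs each, and $0<\varepsilon\le 1/2$, a deterministic algorithm finds a packing of weight at least $(1-\varepsilon)\mathrm{OPT}$ in time*
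$$n^{(t\varepsilon^{-1}\log\log n)^{O(1)}}$$
*times a polynomial in the input length. The same holds if the shapes have positive integer sizes and the total size is limited by a budget $s$ given in unary.*

For segmentation, let $\Pi_{in}$ and $\Pi_{ex}$ be inhomogeneity measures that are constant on pixels, and put $f=\Pi_{ex}-\Pi_{in}$. The Cardinal-SC problem of [3] is
$$\max\int_{\mathcal R}f\qquad\text{s.t.}\qquad \mathcal R=\Big(\bigcup_{j\in\mathcal I_\oplus}\mathcal S_j\Big)\Big\backslash\Big(\bigcup_{j\in\mathcal I_\ominus}\mathcal S_j\Big),\quad |\mathcal I_\oplus|+|\mathcal I_\ominus|\le s .$$

**Theorem 1.2.** *Fix $t$, $\Delta$ and $\varepsilon$. For any dictionary of $n$ shapes with at most $t$ sides, any image and any $s$, one can find a composition $\widehat{\mathcal R}$ of at most $s$ shapes such that*
$$\int_{\widehat{\mathcal R}}f\ \ge\ \int_{\mathcal R}f-\varepsilon\int_{\mathcal R}f^+$$
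*for every composition $\mathcal R$ of at most $s$ shapes, each overlapping at most $\Delta$ of the others. The running time is $n^{(\log\log n)^{O(1)}}$ times a polynomial in the input length.*

The overlap bound concerns only $\mathcal R$. The dictionary itself may overlap arbitrarily. If $f\ge0$ on $\mathcal R$, the guarantee is a factor $1-\varepsilon$.

### 1.2 Notation and Organization

We write $w(\cdot)$ for total weight and take logarithms to base two. With implicit rounding up, set
$$L=\max\{4,\log(tn+2)\},\qquad h=\frac t\varepsilon\log L,\qquad \lambda=\frac{100\,tL}{\varepsilon},\qquad M=h^cL,$$
$$K_1=M^{20},\qquad K_{i+1}=K_i^{20}\ \ (i=1,2,3),\qquad T=100\log K_4 .$$
The notation $\tilde O$ hides factors $(t\varepsilon^{-1}\log M)^{O(1)}$, with constants independent of $c$. Since $\log M=O(ch)$, we can fix the absolute constant $c$ so that every quantity shown below to be $\tilde O(L)$ is at most $\varepsilon M$.

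Section 2 presents the algorithm. Section 3 introduces regions, their descriptions and the separator theorem. Section 4 builds the decomposition behind Theorem 1.1, and Section 5 derives Theorem 1.2. Section 6 lists what remains open. The longer proofs are in Section 7, and the Appendix summarizes the notation.

## 2 A Linear Program for the Packing Problem

Section 3.2 defines a polynomial-time decoder that turns a bit string into a planar region, and hence into the set of dictionary shapes contained in that region. Let $\mathcal F$ consist of $\emptyset$ and the sets decoded from strings of at most $Lh^{c'}$ bits, for a large constant $c'$.

A *split* of $S\in\mathcal F$ is a triple $(S_1,S_2,Z)$ of disjoint subsets of $S$ such that $S_1,S_2\in\mathcal F$, the set $Z$ is a packing of at most $h^c$ shapes, and shapes from different members of the triple do not overlap. Put $z_0=0$ and
$$z_{i+1}(S,k)=\max\big\{w(Z)+z_i(S_1,k_1)+z_i(S_2,k_2)\big\}.\tag{1}$$
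The maximum is over all splits of $S$ and all $k_1,k_2\ge0$ with $k_1+k_2+\mathrm{size}(Z)\le k$.

As usual for such recursions [16], $z_M(\mathfrak D,s)$ is the value of a linear program: minimize it subject to each left side of (1) being at least every term on its right. Tracing the maximizers gives a packing of that weight within the budget. Since $|\mathcal F|\le2^{Lh^{O(1)}}$, Theorem 1.1 follows from the next result.

**Theorem 2.1.** *For every packing $O$ there is a tree of splits, rooted at $\mathfrak D$ and of depth at most $M$, whose sets $Z$ lie in $O$ and have total weight at least $(1-5\varepsilon)w(O)$.*

The construction below uses $O$ freely. It only has to show that the tree exists.

## 3 Preliminary Notions and Results

### 3.1 Basic Concepts

After a monotone change of the $x$-axis, the tips have distinct integer abscissas in $(0,2^L)$. Add two horizontal arcs over $[0,2^L]$, above and below all shapes. Let $\Gamma$ be the set of all arcs, so that $|\Gamma|\le2^L$. Non-integer abscissas are *generic*. Inclusions between shapes and regions are meant over generic abscissas.

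Fix a packing $O$ of weight $W_0$. Its arcs and the two added arcs are called *bars*. A bar has the weight of its shape. It *meets* an interval $J$ if its projection overlaps $J$ in positive length, and it *spans* $J$ if its projection contains $J$. If it meets $J$ without spanning it, it is *partial* in $J$, and it then has a tip in the interior of $J$.

The relation "lies below at some generic abscissa" is acyclic on bars. Indeed, in a shortest cycle take a bar whose right end is leftmost. Both its neighbors are defined just left of that end, so the cycle can be shortened. We may therefore give the bars distinct integer *heights* that respect this relation.

**Definition 3.1.** An *edge* consists of a bar $a$, an interval with integer ends inside the projection of $a$, and an arc of $\Gamma$ defined over that interval. We say that the edge lies on $a$, and it has the height of $a$.

A *region* $P$ is a finite set of edges. Edges of equal height have the same arc and disjoint intervals. Over each generic abscissa there must be an even number of edges, with arcs strictly ordered as their heights are. The open vertical intervals between the first and second arcs, the third and fourth, and so on, are the *sections* of $P$. We identify $P$ with the union of its sections.

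Replacing each arc by the horizontal segment at its height gives the *straightened* region $P^\flat$, which is rectilinear.

Each region of our construction has a set $O(P)\subseteq O$ of *alive* shapes. We maintain the following invariant: over each generic abscissa, their bars lie in sections of $P$ and are ordered relative to the edges as the heights prescribe. An alive shape is then contained in $P$, because an edge between the two ends of one of its vertical cross-sections would lie on a bar passing through the shape. The root region is bounded by the two added arcs.

### 3.2 Describing a Region

Let $a$ be a bar alive in $Q$, and let $X$ be an interval with integer ends inside its projection. The *container* $U(Q,a,X)$ is the set of arcs that are defined over $X$ and lie in the same section of $Q$ as $a$ throughout $X$. For empty $X$ it is $\Gamma$. A container shrinks when $Q$ shrinks or $X$ grows. It is determined by $Q$, by $X$, and by the number of edges of $Q$ lower than $a$. In particular, it can be named without naming $a$.

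A *range* is the set of arcs that are defined over a given integer interval and lie weakly between two given arcs there. There are $2^{O(L)}$ ranges. For a container $U$ and an integer $r$, the greedy hitting set algorithm therefore finds a list of $O(2^rL)$ arcs meeting every range $\mathcal A\subseteq U$ with $|\mathcal A|\ge2^{-r}|U|$.

A *word* has $O(\log M)$ bits, enough for a few pointers into lists of length $K_4$. A *description* is a sequence of instructions of four kinds:

- **(D1)** Spell out an integer or an arc, in at most $L+1$ words.
- **(D2)** Introduce a child, an endpoint or the midpoint of a known dyadic interval, in one word. The *known* intervals are $[0,2^L]$, those already introduced, and those with an introduced integer in their interior.
- **(D3)** Name a container of a region already described, a number $r$, and an arc in the corresponding greedy list, in $r+O(1)$ words.
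- **(D4)** Describe a region by listing its edges in order of height. Each edge takes one word, which points to its endpoints and its arc.

The decoder outputs the last region described.

### 3.3 Separators with Prices

The following lemma is a variant of the classical planar separator theorems [15, 18, 11]. We prove it in Section 7 in the form we need.

**Lemma 3.2.** *Let $G$ be a connected plane multigraph with faces of length at most ten and vertex costs $\mu(v)>0$. Put $\rho^2=\sum_v\mu(v)^2$. Suppose the faces have masses below $1/20$ that sum to one. Then some union of faces has mass in $[1/20,19/20]$, and its boundary edges lie on at most four walks of total vertex cost $O(\rho)$, counted with multiplicity.*

Now consider at most $N$ disjoint horizontal segments at integer heights, called *rails*. Integer abscissas are called *columns*, and "near" a column means at distance less than $1/4$. We assume the following.

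- The endpoints of the rails have distinct abscissas, each near a column.
- Each rail $a$ has a *price* $\lambda_a\in[1,\lambda]$, where $\lambda\le N$.
- Each column has a price in $[1,\lambda]$, no larger than that of any rail ending near it.
- Some rails are *solid*. Every other rail has a *toll* $u_a\in[0,\lambda_a]$.
- The highest and lowest rails are solid and extend beyond all others.

A *rung* is a vertical segment near a column, with both ends on rails, whose interior meets no solid rail. Its price is the sum of the prices of its column and its two end rails. The *cost* of a family of rungs is their total price plus the tolls of the rails they meet, each toll counted once.

**Theorem 3.3.** *Put*
$$A=\lambda^2+\sum_{a\text{ solid}}\lambda_a^2+\sum_{a\text{ not solid}}u_a\lambda_a .$$
*Let $\nu$ be a probability measure on centers of unit squares between the two extreme rails. Suppose that $\nu$ gives mass at most $1/100$ to every vertical segment avoiding the solid rails. Then there is a rectilinear set $\Omega$ with $1/20\le\nu(\Omega)\le19/20$ whose horizontal boundary lies on rails, and whose vertical boundary is the sum modulo two of a family of rungs of cost $O(\sqrt A\log^2N)$.*

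The essential point is that $A$ is linear in the prices of the non-solid rails. A dependence on $u_a\lambda_a^2$ would not sum over the recursion.

## 4 Extended Tools and Analysis

### 4.1 Stages and Contexts

First discard the shapes of $O$ lighter than $\varepsilon W_0/n$. We then subdivide the root region in $L+1$ *stages*. A stage consists of $T$ pairs of rounds. The first round of a pair reduces the weight of each current region, and the second shortens its description. A region with no alive shapes is a leaf. The depth is $2T(L+1)=\tilde O(L)\le M$. We maintain that every region has at most $M(T+1)$ edges.

Along a branch, let $P_\tau$ be the region at the end of stage $\tau$, and let $P_0$ be the root. Let $\sigma=\sigma(\tau)$ be $\tau$ with its lowest nonzero binary digit cleared. The *context* of stage $\tau$ is $Q=P_\sigma$, and we describe $P_\tau$ relative to it. As in the logarithmic method [5], each region then depends on only $O(\log L)$ earlier ones.

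When a region is cut, certain sets of bars are *flagged*. At the end of the next stage we locate the highest and lowest alive bars of each flagged set. We then discard all shapes in the regions that hold these bars. This guarantees:

**(F)** *If a bar $a$ of a set flagged in stage $\tau$ survives stage $\tau+1$, then that set contains a higher bar and a lower bar that were alive, at the end of stage $\tau+1$, in regions disjoint from that of $a$.*

Sections 4.2–4.5 describe one cut of a region $P$ in stage $\tau$. Let $W=w(O(P))$ be its weight before the cut.

### 4.2 Bands and Cores

The alive bars are partitioned into *bands*, which are consecutive in height. Each band has a set of *divided* dyadic intervals, closed under taking parents. The maximal undivided intervals are its *leaves*. Initially there is one band and nothing is divided. Sub-bands and child regions inherit these data.

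For a bar $a$, let $\mathcal D_a$ be the set of divided intervals of its band that it meets. This set is frozen when $a$ ceases to be alive. The *core* $X_a$ is the union of the leaves that $a$ spans. Both $\mathcal D_a$ and $X_a$ grow with time. The ends of a nonempty core are endpoints or midpoints of members of $\mathcal D_a$.

Begin the cut by refining the bands greedily. After refinement, no band straddles the height of an edge, and each band with more than one bar weighs at most $W/K_1$. Next, divide leaves until every leaf $J$ of every band satisfies
$$w(\text{bars partial in }J)\le w(\text{bars spanning }J)+W/K_2 .\tag{2}$$
At each division, flag the bars of the band that meet $J$. Whenever some $|\mathcal D_a|$ exceeds $\lambda/10$, discard the shape of $a$ at once.

A bar is partial in at most $2L$ dyadic intervals, and at each division the partial bars outweigh the spanning ones. Over the whole construction, therefore, $\sum_aw(a)|\mathcal D_a|\le4tLW_0$. The cap on $|\mathcal D_a|$ thus discards weight at most $\varepsilon W_0$.

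One cut makes at most $2tLK_2$ divisions and creates at most $2tK_1+M^2$ new bands. Hence a region has at most $K_1^2$ bands, each with fewer than $K_2^2$ leaves.

The *length* $p(e)$ of an edge $e$ on a bar $a$ is the least number of words that, given the description of $Q$, introduce its arc, its endpoints and all of $\mathcal D_a$, and then list the edge. Spelling everything out gives $p(e)\le\lambda$. Put $\Xi(P)=\sum_ep(e)$. We describe $P_\tau$ by appending these $\Xi(P_\tau)$ words to the description of $Q$.

Write $\mathcal D_a(i)$ and $X_a(i)$ for the values at the end of stage $i$. Put $\mathcal D_a(-1)=\emptyset$ and $U_a(i)=U(P_i,a,X_a(i))$.

**Lemma 4.1.** *For every bar $a$ alive in $P$, all intervals of $\mathcal D_a(\sigma-1)$ are known from the description of $Q$.*

### 4.3 Lanes and Proxies

A bar is *heavy* if it weighs more than $W/K_3$, and *light* otherwise. Partition the light bars into at most $K_3^2$ *strips*. A strip is consecutive in height, weighs at most $2W/K_3$, and straddles no edge or heavy bar.

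A *lane* consists of the bars of one strip that have the same nonempty core $X$. Its range $\mathcal A$ is the set of arcs lying between its lowest and highest bars over $X$. Flag every lane. Altogether, this cut flags at most $2K_3^3$ sets.

**Lemma 4.2.** *If $a$ belongs to a lane with range $\mathcal A$, then $\mathcal A\subseteq U_a(\sigma)$. If $a$ survives stage $\tau+1$, then also $U_a(\tau+1)\subseteq\mathcal A$.*

Give such a bar the price
$$\lambda_a=1+\big|\mathcal D_a\setminus\mathcal D_a(\sigma-1)\big|+\Big\lceil\log\frac{|U_a(\sigma)|}{|\mathcal A|}\Big\rceil\ \le\ \lambda .\tag{3}$$
By Lemmas 4.1 and 4.2, $O(\lambda_a)$ words introduce $\mathcal D_a$, the ends of $X_a$, and some arc of $\mathcal A$. We call this arc the *proxy* of $a$. Heavy bars get price $\lambda$, and light bars with empty core get price zero.

### 4.4 Loads

A proxy follows its bar only over the core. A cut that crosses the rest of the bar must be charged to other bars.

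The *class* of a bar is the smallest dyadic interval containing its projection. Fix a band, a leaf $J$ and a class $I$. Among the light bars of this band and class, let $S$ be those partial in $J$, and let $S'$ be those spanning $J$. The triple is *active* if
$$w(S)\ge\max\{w(S'),\,2W/K_2\}.$$
For every active triple, distribute the weight $w(S)$ over all bars of the band that span $J$, in proportion to their weights. Such bars exist by (2).

Let $w^+(a)$ be $w(a)$ plus everything that $a$ receives. By (2), $w^+(a)\le3K_2^2w(a)$. The total $w^+$-weight of a band is at most three times its weight. Let $w^*(a)$ be the maximum of $w^+(a)$ over all cuts.

**Lemma 4.3.** $\sum_aw^*(a)=\tilde O(W_0)$.

### 4.5 Cutting a Region

For a large absolute constant $C$, put
$$\Lambda=W+\sum_aw^+(a)\lambda_a,\qquad \theta=\frac1\Lambda\Big(\frac{M}{Ct\log^2M}\Big)^2,\qquad \kappa=\max\{1,\Xi(P)/M\}.$$

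A *type* consists of the light bars of one band that have the same nonempty core. There are at most $K_2^5$ types, and $w^+/w$ is constant on each. Ignore the types of weight below $W/K_2^9$. Their total $w^+$-weight is at most $W/K_2$.

In any other type, the bars priced at most twice the weighted average carry at least half the weight. They therefore occupy at least $K_2^5$ strips. Choose one such *representative* for each type, all in different strips. Discard the shapes with a bar in a chosen strip. They weigh at most $2K_2^5W/K_3$.

In the straightened plane, use the following rails.

- The core of each representative $a$ is a rail with price $\lambda_a$ and toll $\theta w^+(\text{its type})$.
- Each heavy bar $a$ is a rail with price $\lambda$. It is solid if $\theta w(a)\ge\lambda$, and otherwise has toll $\theta w^+(a)$.
- Each edge $e$ of $P$ is a solid rail with price $\lceil p(e)/\kappa\rceil$.
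- Two solid rails of price $\lambda$ enclose everything.

No toll exceeds its price, because $\theta W\le M^2$ and one-bar bands receive no load. A column gets the least price of a rail ending there, or $\lambda$ if there is none. Lengthen the rails slightly to make the abscissas of their ends distinct.

The measure $\nu$ depends on the round.

*Weight round.* If some shape $v$ weighs more than $W/100$, skip the whole cut, set $Z=\{v\}$ and pass to $P\setminus v$. Otherwise, each shape $v$ puts mass $w(v)/W$ half a unit above a bar starting at its leftmost tip, and half a unit to the right of that tip. These points have distinct abscissas.

*Length round.* If $\Xi(P)\le M$, do nothing. Otherwise, each edge $e$ puts mass $p(e)/\Xi(P)\le1/100$ at the center of a unit square directly above it. A vertical segment avoiding the edges contains at most one of these points.

Apply Theorem 3.3, and replace $\Omega$ by the union of the unit squares whose centers it contains. Let $Z$ be the set of shapes with a solid heavy bar met by a rung. Discard every other shape with a heavy bar met by a rung. Also discard every shape with a *severed* light bar, meaning one that has parts on both sides of $\Omega$.

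The straightened children are $P^\flat\cap\Omega$ and $P^\flat\setminus\Omega$, with the straightened shapes of $Z$ removed. An edge lying on an old edge keeps its arc. An edge on a representative uses the proxy, and an edge on a heavy bar uses the bar itself.

**Proposition 4.4.** *The children are regions. They and the shapes of $Z$ are pairwise disjoint and contained in $P$, and $|Z|\le h^c$. Every remaining shape can be kept alive in one child. Moreover:*

*(a) each child has at most $M/100$ more edges than $P$, and $M$ words introduce all new arcs and endpoints;*

*(b) after a weight round, each child has weight at most $0.99W$ and length at most $\Xi(P)+\kappa M/100$;*

*(c) after a cut in a length round, each child has length at most $0.96\,\Xi(P)$;*

*(d) the weight discarded in this subsection is at most $\tilde O(\Lambda/M)+W/M^2$.*

### 4.6 Recovery of a Near-Optimal Packing

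*Proof of Theorem 2.1.* By Proposition 4.4, a stage divides the weight of a region by at least $K_4$. Hence nothing is alive after $L+1$ stages. The sets of shapes contained in the regions, together with the sets $Z$, form a tree of splits provided that the descriptions are short.

*Descriptions.* Suppose a stage starts with at most $M$ edges, so that $\Xi\le\lambda M$. A pair of rounds replaces $\Xi$ by at most $\max\{M,0.97\,\Xi\}$. The stage therefore ends with $\Xi\le M$, and so with at most $M$ edges. Together with (a), this proves the bound on the number of edges assumed in Section 4.1.

Following the chain of contexts, each $P_\tau$ has a description of $O(M\log L)$ words. A region within stage $\tau$ is described by $P_{\tau-1}$, by $Q$, and by $O(MT)$ further words. All descriptions thus have $Lh^{O(1)}$ bits.

*Total price of a bar.* Put
$$\psi_a(i)=|\mathcal D_a(i)|+\log\frac{|\Gamma|}{|U_a(i)|},\qquad\psi_a(-1)=0 .$$
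This sequence is nondecreasing and at most $\lambda$. Suppose that $a$ survives stage $\tau+1$. Then it is light in every cut of stage $\tau$, since weights fall by a factor $K_4$ in stage $\tau+1$. For those cuts, (3) and Lemma 4.2 give
$$\lambda_a\le2+\psi_a(\tau+1)-\psi_a(\sigma(\tau)-1).$$

For each $j$, an index lies in at most two of the intervals $(\sigma(\tau)-1,\tau+1]$ with $\tau-\sigma(\tau)=2^j$. The right sides therefore sum over $\tau$ to $O(\lambda\log L)$. In the last two stages of the life of $a$, use $\lambda_a\le\lambda$. Since a stage has at most $2T$ cuts, the prices of $a$ over all cuts sum to $\tilde O(L)$.

*Total loss.* Lemma 4.3 now gives
$$\sum_{\text{cuts}}\Lambda\le\tilde O(L)\Big(W_0+\sum_aw^*(a)\Big)=\tilde O(L)\,W_0 .$$
So the terms $\tilde O(\Lambda/M)$ in (d) sum to at most $\varepsilon W_0$.

The flags of one cut discard at most $4K_3^3$ regions, each of weight at most $W/K_4$. With the last term in (d), this costs at most $2W/M^2$ per cut, and at most $2W_0/M$ overall. The initial discard and the cap on $|\mathcal D_a|$ each cost at most $\varepsilon W_0$. Every other shape ends in some set $Z$. ∎

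## 5 Application to Image Segmentation

We reduce composition to packing by treating small clusters as single shapes, as [1] does for sparse subsets of polygons. We use two published facts.

- An intersection graph of path-connected planar sets with $m$ edges has a balanced separator of size $O(\sqrt m\log m)$ [17].
- Consider a subgraph-closed class with bounded degree and strongly sublinear separators. For every $\delta>0$ there is $q$ such that each graph in the class has a random vertex set, containing each vertex with probability at most $\delta$, whose removal leaves components of at most $q$ vertices [12, Lemma 4].

*Proof of Theorem 1.2.* Apply these facts to the overlap graph of the shapes of $\mathcal R$, with $\delta=\varepsilon/(2\Delta+2)$. Remove the random set, and also every positive shape that overlaps one of its members. Up to a null set, the remaining composition $\mathcal R'$ is contained in $\mathcal R$. Each point of $\mathcal R$ is lost with probability at most $\varepsilon/2$. For some outcome, therefore,
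$$\int_{\mathcal R'}f\ge\int_{\mathcal R}f-\frac\varepsilon2\int_{\mathcal R}f^+ .$$

A *cluster* is a composition of at most $q$ dictionary shapes with a connected overlap graph. Represent it by the union of all its shapes, positive and negative. This union is a shape with $O(q^2t^2)$ sides. Its size is the number of constituents, and its weight is the integral of $f$ over the composition. Keep only the clusters of positive weight. There are $n^{O(q)}$ of them.

A packing of clusters is a composition whose integral is the weight of the packing. The components of $\mathcal R'$ with positive weight form such a packing, of size at most $s$. Its weight lies between $\int_{\mathcal R'}f$ and $\int_{\mathcal R}f^+$. Theorem 1.1 with accuracy $\varepsilon/2$ completes the proof. ∎

Some restriction on $\mathcal R$ is necessary. Represent the vertices of a graph by thin rectangles along lines in general position. For each graph edge, give $f$ unit mass at the crossing of its two rectangles. Cardinal-SC then asks for $s$ vertices covering as many edges as possible, which is APX-hard [20]. Without an overlap bound, Theorem 1.2 would thus place NP in quasi-polynomial time.

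## 6 Future Extensions

Our running time falls short of polynomial, and the existence of a polynomial-time scheme for segments remains open. The exponent also grows with $t$, so for shapes with very many arcs the scheme of [1] remains the best available. Removing this dependence would require a substitute for vertical lines.

The constants are large, and we make no claim of practical speed. Our program is much larger than the $\ell_1$ proxy of [3], whose behavior we have not analyzed. It would be useful to know whether a small subfamily of $\mathcal F$ already improves that proxy on real images.

## 7 Proof of the Main Results

### 7.1 Proof of Lemma 3.2

In each face of length above three, repeatedly cut off the corner at a cheapest vertex. Give the cut-off triangles no mass. Each diagonal stands for a walk of at most nine original edges, whose inner vertices cost no more than its ends. A union of new faces determines a union of old faces with the same mass, whose boundary is obtained by expanding the diagonals modulo two. We may therefore assume that all faces have length at most three.

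Take a shortest-path tree. Let $d(v)$ be the cost of the path from the root to $v$, including both ends. The dual spanning tree has degree at most three. Hence some non-tree edge $e$ has a fundamental cycle $C_e$ with mass at least $0.3$ on each side.

Let $V_r=\{v:d(v)-\mu(v)\le r<d(v)\}$. Since $\int\mu(V_r)\,dr=\rho^2$, we can select an arithmetic progression of values $r$, with difference $\rho$, such that $\sum_r\mu(V_r)\le\rho$.

Call a face *$r$-near* if it has a vertex with $d\le r$. The $r$-near faces are connected in the dual. Fix a face incident with $e$. Let $D_r$ be its dual component among the faces that are not $r$-near, or the empty set if it is $r$-near. Both $D_r$ and its complement are connected in the dual, so its boundary is empty or a simple cycle. The vertices of this cycle lie in $V_r$.

If a selected $D_r$ has mass in $[1/20,19/20]$, we are done. Otherwise, some selected $r$ has $D_r$ of mass above $19/20$ and $D_{r+\rho}$ of mass below $1/20$. Take the faces of $D_r\setminus D_{r+\rho}$ inside $C_e$. Their mass lies in $[0.2,0.7]$.

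Their boundary lies on the two level cycles and on the edges of $C_e$ with both faces in $D_r\setminus D_{r+\rho}$. An end $v$ of such an edge has $d(v)>r$. It also has $d(v)-\mu(v)\le r+\rho$. Otherwise, no face incident with the tree path from $v$ down to $e$ would be $(r+\rho)$-near, and all these faces would belong to $D_{r+\rho}$. Thus $r<d(v)\le r+2\rho$. The edges in question lie on two tree paths of cost at most $3\rho$ each, possibly joined by $e$. ∎

### 7.2 Proof of Theorem 3.3

**Normalization.** Let $\beta$ be a large absolute constant, and round all prices up to powers of $\beta$. A rail of price $\beta^j$ has *level* $j$, where $0\le j\le H=O(\log N)$. Raise the two extreme rails to level $H$.

Make each non-solid rail solid independently with probability $\min\{1,C'u_a\log N/\lambda_a\}$, for a large constant $C'$. There are $O(N^3)$ combinatorially distinct vertical segments. So with positive probability $A$ grows by only a factor $O(\log N)$ and, for every $j$,
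$$\text{a vertical segment avoiding solid rails meets level-$j$ toll at most }\beta^j.\tag{4}$$
Fix such an outcome. Rungs in the new sense are rungs in the old sense. Give each solid rail a toll equal to its price, and put $q=4(H+1)$.

**Pieces.** A *track* is a point on a rail, or a sequence of rungs joined consecutively along common rails. Its *$j$-cost* is the total price of its rungs plus the tolls of the distinct rails of level below $j$ that it meets.

We construct *pieces* for $j=H,\dots,0$. Let $Y_j$ be the union of the pieces of level at least $j$. The *fragments* of level $j$ are the components of the level-$j$ rails after removing $Y_{j+1}$. Each fragment carries the toll of its rail.

Suppose that some track avoids all existing pieces, has $j$-cost at most $q\beta^j$, and meets fragments of total toll at least $\beta^j$. Take its shortest initial part with the last property. By (4), the toll of the fragments it meets is at most $3\beta^j$. Perturb its rungs so that their abscissas differ from each other, from those of all earlier rungs, and from those of all rail ends. Moving into a rail when at its end preserves the fragments met. The track and the closures of these fragments form a new piece of level $j$.

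Repeat this as long as possible, starting with the two extreme rails. Each step uses up a fragment, so the process ends, and then
$$\text{a track avoiding $Y_j$ with $j$-cost at most $q\beta^j$ meets level-$j$ toll below }\beta^j.\tag{5}$$
In particular, all solid rails lie in $Y_0$.

A piece is a *root* if all its fragments are whole rails. Distinct roots of level $j$ use disjoint sets of level-$j$ rails, each of toll at least $\beta^j$. Therefore
$$\rho^2:=\sum_{\text{roots}}\beta^{2\,\mathrm{level}}\le\sum_au_a\lambda_a=O(A\log N).\tag{6}$$

**The plane graph.** From each rail end in $Y_0$, draw vertical *walls* up and down until they hit $Y_0$. Extend the rungs of the pieces in the same way, and omit unbounded rays. Together with $Y_0$, this gives a connected plane graph whose bounded faces are rectangles. Assign each vertex to the first piece that contains it.

Within each piece, build a spanning tree on its vertices. Add the segments of the track in order, then the fragments, and skip edges that close a cycle. Attach each non-root piece to a piece of higher level by the last edge of a fragment that is not a whole rail. The result is a forest with one tree for each root.

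Contract each tree to a vertex of cost $\beta^j$, where $j$ is the level of its root. The interior of a horizontal side of a face contains no rail end and touches no rung of a piece, so the side has at most two non-forest edges. A vertical side consists of at most two walls and part of one rung, from which the forest omits at most one edge. The outer face has two non-forest edges. All contracted faces therefore have length at most ten.

If a face has $\nu$-mass at least $1/20$, two rungs inside it enclose mass between $1/20$ and $1/20+1/100$. By (4) they cost $O(\lambda)$, and we are done. Otherwise, Lemma 3.2 gives a balanced set $\Omega$ and at most four walks.

**Expanding the walks.** A *passage* is a tree path, within one piece, between a vertex and the start of the track. Replace each visit of a walk to a contracted vertex by a route to the start of its root piece and back. Such a route uses $O(1)$ passages and attaching edges per level.

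The boundary of $\Omega$ is the sum modulo two of its non-forest edges and their routes, because the difference is an even subgraph of a forest. It therefore suffices to bound the cost of the expanded walks.

Call their passages, attaching edges and non-forest edges *steps*. A passage has the level of its piece. An edge has the larger level of the pieces to which its ends are assigned. A step of level $j$ has *size* $\beta^j$. The total size is $O(\rho)$, and steps of level below $j$ avoid $Y_j$.

A passage traverses the segments of its piece in decreasing order. It thus uses each segment at most once, and at most one fragment. Every vertex of a level-$j$ piece lies on a rail of price at most $q\beta^j$. The columns of its rungs, and of the walls drawn from it, obey the same bound. Together with (4), this gives an absolute constant $C_0\ge1$ such that, for a step of level $j$,
$$\text{price of its rungs}+\text{tolls of levels}\le j\text{ that it meets}\ \le\ C_0q\beta^j.\tag{7}$$
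Take $\beta\ge8C_0$. The following claim controls the remaining tolls.

*Claim. In a run of consecutive steps of total size $S$, the steps of level below $j$ meet level-$j$ toll at most $\beta^j+9C_0S$.*

We use induction on $j$. Group the steps of level below $j$ greedily into consecutive subruns of size at most $\beta^j/(4C_0)$. A subrun either ends the run, precedes a step of level at least $j$, or has size at least $\beta^j/(8C_0)$. So there are at most $1+9C_0S/\beta^j$ subruns.

After its horizontal ends are trimmed, each subrun is a track that avoids $Y_j$ and meets the same rails as before. By (7) and induction, its $j$-cost is at most
$$\frac{q\beta^j}4+\sum_{i<j}\Big(\beta^i+\frac94\beta^j\Big)\le q\beta^j .$$
By (5), it meets level-$j$ toll below $\beta^j$. This proves the claim.

Summing (7) over all steps and the claim over all levels gives cost $O(q\rho+\lambda)$. By (6), this is $O(\sqrt A\log^2N)$. ∎

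### 7.3 Proof of Lemma 4.1

Let $J\in\mathcal D_a(\sigma-1)$. It was divided while cutting some region $P^*$ before stage $\sigma$. By (F), the same band of $P^*$ contains a higher bar $b$ that meets $J$ and was later alive in a region disjoint from $Q$. The straightened regions are disjoint as well.

If an edge of $Q$ ends in the interior of $J$, then $J$ is known. Otherwise, the sections of $Q^\flat$ are the same throughout $J$. The section containing $a$ does not reach the height of $b$. Its upper edge therefore lies on a bar $a'$ that spans $J$ and has height strictly between those of $a$ and $b$.

Every edge of $Q$ lies on an edge of $P^*$ or on a bar that was alive when $J$ was divided. The first case is impossible here, because bands do not straddle edges. Hence $a'$ belonged to the band, and $J\in\mathcal D_{a'}$. The description of $Q$ introduces this set. ∎

### 7.4 Proof of Lemma 4.2

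No edge of $P$ has a height between those of the extreme bars of the lane. Over the core $X$, these bars therefore lie in the same section of $P$ as $a$, and so does every arc between them. Since $P\subseteq Q$ and $X_a(\sigma)\subseteq X$, we get $\mathcal A\subseteq U_a(\sigma)$.

Suppose that $a$ survives stage $\tau+1$. By (F), the lane has bars above and below $a$ that lie outside $P_{\tau+1}$. Both span $X$. Throughout $X$, the section of $P_{\tau+1}$ containing $a$ lies between them. Since $X\subseteq X_a(\tau+1)$, every arc of $U_a(\tau+1)$ belongs to $\mathcal A$. ∎

### 7.5 Proof of Lemma 4.3

This is a stopping-time argument of the kind used for maximal inequalities. For an active triple, let $\mathcal N$ be the set of all bars of the band that meet $J$, and put $\varphi=w(S)/w(\mathcal N)$. Then $K_2^{-2}\le\varphi\le1$. By (2), the spanning bars carry at least a third of $w(\mathcal N)$. A spanning bar $b$ thus receives at most $3\varphi\,w(b)$.

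Fix a cut, a band and a class $I$. Either one leaf contains $I$, or every leaf meeting $I$ lies in one of its halves. In the second case, all bars of the class cross the midpoint of $I$. Moving outward through a half, $w(S\cup S')$ never increases, and it drops by at least half after each active leaf. So only $O(\log M)$ leaves are active for this band and class.

Let $\Phi_I(b)$ be the largest $\varphi$ among all active triples of class $I$, in all cuts, with $b\in\mathcal N$. Set it to zero if there are none. Then
$$w^*(b)\le w(b)\Big(1+O(\log M)\sum_I\Phi_I(b)\Big).\tag{8}$$

Fix $I$ and a threshold $\vartheta$. The tips of a triple are the tips of $S$ in the interior of $J$. Scan the triples with $\varphi\ge\vartheta$ in chronological order, and keep a triple if it shares no tip with one already kept. Each bar has two tips, so the sets $S$ of the kept triples weigh at most $2w(I)$ in total. Here $w(I)$ is the weight of the class.

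If a triple shares a tip with an earlier one, then its band and its leaf are contained in the earlier ones. So is its set $\mathcal N$. Hence
$$w\{b:\Phi_I(b)\ge\vartheta\}\le2w(I)/\vartheta .$$
Summing over dyadic $\vartheta$ down to $K_2^{-2}$ gives $\sum_bw(b)\Phi_I(b)=O(\log M)\,w(I)$. Since $\sum_Iw(I)\le tW_0$, the lemma follows from (8). ∎

### 7.6 Proof of Proposition 4.4

Removing a single shape adds at most $t$ edges, of total length at most $t\lambda\le M/100$. All claims are immediate in that case, so consider a proper cut.

**Cost of the rungs.** The representatives and heavy bars contribute at most $2\theta\Lambda$ to $A$. The edges contribute at most $\lambda\sum_e\lceil p(e)/\kappa\rceil\le\lambda M(T+2)$. This and the remaining term $O(\lambda^2)$ are at most $\theta\Lambda$, by the choice of $c$. We can take $N=K_3^2$. Theorem 3.3 therefore gives rungs of cost $O(M/(Ct))$. Each shape of $Z$ contributes at least $\lambda$ to this cost, so $|Z|\le h^c$.

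**Validity.** A proxy lies between two bars of its strip. No old edge, heavy bar, surviving bar or other representative has a height within that strip. Consequently, over each generic abscissa, the old edges, proxies, heavy bars and surviving bars are all ordered as their heights are. The straightened and true pictures thus have the same order on every generic vertical line. This shows that the children are regions, and it gives the stated disjointness and inclusions.

Every horizontal side of $\Omega$ lies on a rail at the end of a rung. Each bar of a remaining shape therefore lies strictly on one side of $\Omega$. Two bars bounding a vertical cross-section of the shape lie on the same side, since a rail between them would lie on a bar passing through the shape. The interior is connected and the tips have distinct abscissas, so such pairs link all bars of the shape. The shape can thus be kept alive in one child.

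**Parts (a)–(c).** An old edge met by no rung passes unchanged to the child on its side of $\Omega$. Every other edge of a child lies on a rail at the end of a rung, or on a bar of $Z$. A rail with $k$ rung ends carries at most $k+1$ edges of each child. Their endpoints are ends of the rail or columns of those rungs.

Given the description of $Q$, the data of a rail or a column take $O(\kappa)$ words per unit of price. Given also the description of $P$, arcs and endpoints take $O(1)$ words per unit of price. The new edges therefore number $O(M/C)$ and have total length $O(\kappa M/C)$. Their arcs and endpoints take $O(M/C)$ words. For large $C$, this proves (a) and the length bound in (b).

A surviving shape, or an unchanged edge, lies on the same side as its point of $\nu$. Each side has mass at most $0.95$. This gives the rest of (b), and also (c).

**Part (d).** The discarded shapes with heavy bars met by rungs weigh at most $M/\theta$. The chosen strips were counted in Section 4.5. It remains to weigh the severed light bars.

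Such a bar changes side at a column interior to its projection, and some rung near that column covers its height. The height range of a rung covers at most two bands only in part. Over all rungs, these bands weigh at most $2MW/K_1$.

Now consider a band that contains a light bar and is entirely covered by a rung. Say that the rung *traverses* a leaf of this band containing its abscissa. Every severed bar not yet counted meets a traversed leaf of its band.

Let $B$ be the set of bars that span a traversed leaf of their band. Each is a non-solid heavy bar met by a rung, or belongs to a type whose rail is met by a rung, or belongs to an ignored type. Hence
$$w^+(B)\le M/\theta+W/K_2 .$$

Fix a band, a class $I$ containing a severed bar, and a half of $I$. Among the traversed leaves meeting this half, let $J$ be the closest to the midpoint. Every bar of the class that meets one of these leaves also meets $J$. The severed ones therefore weigh at most $w(S)+w(S')$, with $S$ and $S'$ as in Section 4.4. There are three cases.

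- If $w(S)<w(S')$, they weigh at most $2w(S')$, and $S'\subseteq B$.
- If the triple is active, they weigh at most $2w(S)$, and $w(S)$ was distributed to bars of $B$.
- Otherwise, they weigh at most $4W/K_2$.

Each triple is used at most twice, so the first two cases contribute $O(w^+(B))$. The interval $I$ contains the column of a rung in its interior, so the third case occurs at most $2K_1^2LM$ times. The total discarded weight is at most $O(M/\theta)+W/M^2$. Finally, $M/\theta=\tilde O(\Lambda/M)$. ∎

## Appendix

| Notation | Meaning | Section |
|---|---|---|
| $L,h,\lambda,M,K_i,T$ | global parameters | 1.2 |
| $\Gamma$ | all arcs | 3.1 |
| $P^\flat$, $O(P)$ | straightened region, alive shapes | 3.1 |
| $U(Q,a,X)$, $\mathcal A$ | container, range | 3.2 |
| $P_\tau$, $Q=P_{\sigma(\tau)}$ | region after stage $\tau$, its context | 4.1 |
| $\mathcal D_a$, $X_a$ | divided intervals met by $a$, core of $a$ | 4.2 |
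| $p(e)$, $\Xi(P)$ | length of an edge, length of a region | 4.2 |
| $\lambda_a$ | price of a bar | 4.3 |
| $w^+$, $w^*$ | loaded weight, its maximum over all cuts | 4.4 |
| $\Lambda,\theta,\kappa$ | total priced weight and scaling factors of a cut | 4.5 |
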